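\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\pt}{\partial_t}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bP}{\mathbf P}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sm}{\sqrt{\mu}}

\title{Incompressible limit for the Boltzmann equation in bounded domains with large ill-prepared data}
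\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the hard-sphere Boltzmann equation in the diffusive scaling, in any smooth bounded domain of $\R^3$ with diffuse reflection. The fluid part of the initial fluctuation may be large and may carry acoustic waves of order one. We prove that, for small Knudsen number, a strong solution exists with uniform bounds as long as the limiting incompressible Navier--Stokes flow stays regular, possibly for all time, and that it converges strongly. The main obstacle is the oscillating boundary layer which the acoustic waves create at the wall.
\end{abstract}

\maketitle

\section{Introduction}

We study a gas of hard spheres in a container with an isothermal wall. When the Knudsen, Mach and Strouhal numbers all equal $\ep\in(0,1]$, its distribution function solves
\begin{equation}\label{BE}
\ep\pt F^\ep+v\cdot\na_xF^\ep=\frac1\ep Q(F^\ep,F^\ep),\qquad (t,x,v)\in\R_+\times\Omega\times\R^3 .
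\end{equation}
Here $\Omega\subset\R^3$ is smooth, bounded and connected, with outward normal $n$, and
\[
Q(F,G)(v)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|\,\big(F(v')G(v_*')-F(v)G(v_*)\big)\,d\omega\,dv_*,
\]
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. The wall reflects the particles diffusely. With $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, this means
\begin{equation}\label{BC}
F^\ep(t,x,v)=\sqrt{2\pi}\,\mu(v)\int_{v'\cdot n>0}F^\ep(t,x,v')\,v'\cdot n\,dv',\qquad x\in\p\Omega,\ v\cdot n<0 .
\end{equation}

We are interested in the limit $\ep\to0$ when $F^\ep=\mu+\ep\sm f^\ep$ has the same total mass as $\mu$. One expects $f^\ep$ to approach
\begin{equation}\label{f0}
f^0=\Big(\rho^0+u^0\cdot v+\theta^0\,\frac{|v|^2-3}{2}\Big)\sm ,
\end{equation}
whose coefficients solve the incompressible Navier--Stokes--Fourier system
\begin{equation}\label{NSF}
\left\{
\begin{aligned}
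&\pt u^0+u^0\cdot\na u^0-\eta\Delta u^0+\na P^0=0,\qquad \dv u^0=0,\\
&\pt\big(\theta^0-\tfrac25\overline{\theta^0}\big)+u^0\cdot\na\theta^0-\kappa\Delta\theta^0=0,\qquad \rho^0+\theta^0=\overline{\theta^0},\\
&u^0=0,\quad\theta^0=0\quad\text{on }\p\Omega .
\end{aligned}\right.
\end{equation}
A bar denotes the average over $\Omega$, and $\eta,\kappa>0$ are given by \eqref{coef}. The nonlocal term appears because the pressure of a confined gas becomes constant in space but not in time. See \cite{BFO} for the same effect in compressible fluids.

This limit has been justified along two lines. The first, begun in \cite{BGL}, starts from renormalized solutions and leads to Leray solutions \cite{GSR}. Bounded domains are treated in \cite{MSR,SR,JM}. In particular, Jiang and Masmoudi \cite{JM} showed that boundary layers damp the acoustic waves, as \cite{DGLM} had found for compressible fluids. These results allow large ill-prepared data, but give neither uniqueness nor pointwise bounds for the kinetic solution.

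The second line constructs strong solutions on a time interval independent of $\ep$. Without boundaries, we refer to \cite{DEL,BU,Guo06,GT}. In particular, Gallagher and Tristani \cite{GT} reach the lifespan of the fluid solution. In bounded domains, the closest work to ours is that of Esposito, Guo, Kim and Marra \cite{EGKM18}, extended to the Maxwell boundary condition in \cite{GJZ}. There the fluctuation is small and $\pt f^\ep|_{t=0}$ is bounded uniformly in $\ep$, which excludes acoustic waves. The results based on asymptotic expansions, such as \cite{JK,WO}, also start from prepared data. To our knowledge, the uniform existence of strong solutions of \eqref{BE}--\eqref{BC} has remained open for ill-prepared data, even small ones.

We solve this problem for data of any size, on the whole lifespan of the fluid solution. The method comes from the work of Masmoudi, Rousset and Sun on the low Mach number limit with a free surface \cite{MRS} and with a slip wall \cite{MRS0}. The no-slip condition in \eqref{NSF} creates a stronger boundary layer than in those works. For this difficulty at the fluid level, see \cite{MSWZ,GJJO}.

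\subsection{Reformulation of the system}
Set
\[
\Gamma(f,g)=\frac{Q(\sm f,\sm g)+Q(\sm g,\sm f)}{2\sm},\qquad Lf=-2\Gamma(\sm,f),
\]
and $\gamma_\pm=\{(x,v)\in\p\Omega\times\R^3:\pm v\cdot n>0\}$. Then \eqref{BE}--\eqref{BC} becomes
\begin{equation}\label{eqf}
\ep\pt f+v\cdot\na f+\ep^{-1}Lf=\Gamma(f,f),\qquad f=P_\gamma f\ \text{ on }\gamma_-,\qquad f|_{t=0}=f_0^\ep,
\end{equation}
where
\[
P_\gamma f=z[f]\sm,\qquad z[f]=\sqrt{2\pi}\int_{v\cdot n>0}f\sm\,v\cdot n\,dv .
\]
We often drop the superscript $\ep$. The orthogonal projection of $L^2(\R^3)$ onto $\ker L$ is
\[
\bP f=\Big(\rho+u\cdot v+\theta\,\frac{|v|^2-3}2\Big)\sm .
\]
We call $(\rho,u,\theta)$ the moments of $f$ and put $f^\perp=f-\bP f$. We also use
\begin{equation}\label{sigmas}
\sigma=\rho+\theta,\qquad s=\tfrac35\theta-\tfrac25\rho,\qquad\text{so that}\quad\theta=s+\tfrac25\sigma .
\end{equation}

\subsection{Function spaces and notations}
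The scalar products of $L^2(\R^3_v)$, $L^2(\Omega)$ and $L^2(\Omega\times\R^3)$ are $\la\cdot,\cdot\ra_v$, $(\cdot,\cdot)$ and $\la\cdot,\cdot\ra$. The first norm is written $|\cdot|_2$ and the other two $\|\cdot\|$. Let $\nu(v)\sim\la v\ra$ be the collision frequency and let $w=\la v\ra^4$. We set
\[
|g|_\nu=|\nu^{1/2}g|_2,\qquad \|g\|_a=\big\|\,|g|_\nu\big\|_{L^a(\Omega)},\qquad \|g\|_w=\|wg\|_{L^\infty(\Omega\times\R^3)} .
\]
Thus $\|g\|\lesssim\|g\|_2$ and $\|g\|_\infty\lesssim\|g\|_w$. With $d\gamma=|v\cdot n|\,dS\,dv$, the dissipation $\cD(g)\ge0$ is defined by
\[
\cD(g)^2=\ep^{-2}\|g^\perp\|_2^2+\ep^{-1}\int_{\gamma_+}|(1-P_\gamma)g|^2\,d\gamma .
\]
We denote by $\PP$ the Leray projector of $\Omega$ and put $\QQ=\mathrm{Id}-\PP$. A \emph{strong solution} of \eqref{eqf} is a function with $\|f(t)\|_w$ locally bounded which solves the equation along characteristics, in the sense of \eqref{char}.

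\subsection{Main results}

\begin{defi}[Admissible data]\label{def}
A family $(f_0^\ep)$ is admissible if $f_0^\ep=P_\gamma f_0^\ep$ on $\gamma_-$, $\la f_0^\ep,\sm\ra=0$,
\begin{equation}\label{M0}
M_0:=\sup_\ep\big(\|f_0^\ep\|_w+\|\la v\ra\na_xf_0^\ep\|+\ep^{-1}\|Lf_0^\ep\|\big)<\infty,
\end{equation}
and the moments of $f_0^\ep$ converge in $L^2(\Omega)$ to some $(\rho_0,u_0,\theta_0)$.
\end{defi}

We supplement \eqref{NSF} with the initial conditions
\begin{equation}\label{IC}
u^0|_{t=0}=\PP u_0,\qquad\big(\theta^0-\tfrac25\overline{\theta^0}\big)\big|_{t=0}=\tfrac35\theta_0-\tfrac25\rho_0 .
\end{equation}

\begin{thm}[Uniform estimates]\label{thm1}
Let $(f_0^\ep)$ be admissible and let $T\in(0,\infty]$. Assume that the Navier--Stokes equations in \eqref{NSF}, with datum $\PP u_0$, have a weak solution
\begin{equation}\label{serrin}
u^0\in L^\infty(0,T;L^4(\Omega))\cap L^2(0,T;H_0^1(\Omega)).
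\end{equation}
Then there is $\ep_0>0$ such that, for $\ep\le\ep_0$, problem \eqref{eqf} has a strong solution $f^\ep$ on $[0,T)$, and
\[
\sup_{\ep\le\ep_0}\Big\{\operatorname*{ess\,sup}_{t<T}\Big(\|f^\ep\|_{16/5}+\|\ep\pt f^\ep\|+\ep^{15/16}\|f^\ep\|_w+\ep^{2/5}\cD(f^\ep)\Big)+\int_0^T\cD(f^\ep)^2dt\Big\}<\infty .
\]
Moreover $\|f^\ep(t)\|\le Ce^{-ct}$, with $C,c>0$ independent of $\ep$. The solution is unique among those satisfying $\ep\|f\|_w\le\delta_0$, where $\delta_0>0$ depends only on $\Omega$.
\end{thm}

\begin{rmk}
Take any $(\rho_0,u_0,\theta_0)\in H^1\cap L^\infty$ with $\overline{\rho_0}=0$ and with $u_0=0$, $\theta_0=0$ on $\p\Omega$. For small $\ep$, the local Maxwellians with density $1+\ep\rho_0$, velocity $\ep u_0$ and temperature $1+\ep\theta_0$ give an admissible family. Neither $\dv u_0$ nor $\na(\rho_0+\theta_0)$ has to be small, so $\pt f^\ep|_{t=0}$ is in general of size $\ep^{-1}$. What Definition \ref{def} does exclude is a kinetic initial layer, since it forces $(f_0^\ep)^\perp=O(\ep)$.
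\end{rmk}

\begin{rmk}
Since $\PP u_0\in H^1\subset L^4$, condition \eqref{serrin} holds for some $T>0$ \cite{Giga86}, and for every $T$ below the lifespan of the regular solution. It holds with $T=\infty$ if, for example, $\|\PP u_0\|_{L^4}$ is small, whatever the size of $\rho_0$, $\QQ u_0$ and $\theta_0$. As usual, $F^\ep$ stays nonnegative if it is so initially \cite{Guo10,EGKM18}. We shall not use this fact.
\end{rmk}

\begin{thm}[Convergence]\label{thm2}
Under the assumptions of Theorem \ref{thm1}, let $f^0$ be given by \eqref{f0}, \eqref{NSF} and \eqref{IC}. Then
\[
\int_0^T\|f^\ep-f^0\|_2^2\,dt\longrightarrow0\qquad\text{as }\ep\to0 .
\]
Moreover, $(\PP u^\ep,s^\ep)\to(u^0,\theta^0-\frac25\overline{\theta^0})$ in $C([0,T'];L^2(\Omega))$ for every $T'<T$.
\end{thm}

No convexity or other geometric condition on $\Omega$ is needed. We do not obtain a rate of convergence.

\subsection{Main difficulties, general strategies}
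In \cite{EGKM18}, the bound on $\pt f$ gives a bound on $\cD(f)$ at each time, hence an $L^6$ bound, and this closes the nonlinear estimates. Formally, an acoustic wave of order one creates at the wall a layer of order one and thickness $\sqrt\ep$. Then $\cD(f)\sim\ep^{-1/4}$ at early times, and this chain breaks at its first link.

We follow instead the scheme of \cite{MRS}. One differentiates with the weighted derivative $\ep\pt$, as in \cite{MS}, and splits the unknown into a fast and a slow part. The equations turn the bound on $\ep\pt$ into space regularity for the fast part. The slow part solves a parabolic problem whose boundary values come from the fast part, and it is estimated through the Green function. The highest norms are allowed to blow up at a controlled rate.

The conormal derivatives of \cite{MRS} are not available here, because strong solutions may be discontinuous in a nonconvex domain. We therefore take no space derivative of $f$. We aim only at an $L^p$ bound with $p>3$, and treat the slow part by duality, as in the theory of very weak solutions \cite{FGS}. The bound on $\ep\pt f$ gives $\cD(f)\lesssim\ep^{-1/2}$, which corresponds exactly to the critical exponent $p=3$. The central step is to improve this by a power of $\ep$.

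\subsection{Sketch of the proof}\

\textbf{Step 1: $L^\infty$ estimate.} A bound on $\|f\|_p$ gives $\|f\|_w\lesssim\ep^{-3/p}$, so $\ep f$ is small.

\textbf{Step 2: Energy estimates.} The dissipation controls $\bP f$ in $L^2_t(H^1+\ep L^2)$. Under a Serrin condition, this gives energy estimates for $f$ and $\ep\pt f$.

\textbf{Step 3: The fast part.} The conservation laws bound $\QQ u$ in $H^1$, and $\sigma$ in $H^1$ up to a remainder of the size of $f^\perp$.

\textbf{Step 4: The slow part.} A first duality estimate gives $(\PP u,s)$ half a derivative in $L^2$. It follows that $f$ and $\ep\pt f$ are almost orthogonal, so that $\cD(f)\lesssim\ep^{-2/5}$. A second duality estimate then gives the $L^p$ bound.

\textbf{Step 5: Passage to the limit.} The acoustic waves disappear, and the Serrin norm of $f^\ep$ converges to that of $f^0$. This closes the bootstrap up to time $T$.

\medskip
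\textbf{Structure of the paper.} Section 2 states the a priori estimates, and Sections 3 and 4 collect preliminaries. Step 1 is carried out in Section 5, Step 2 in Section 6, and Steps 3 and 4 in Section 7. Section 8 treats the convergence, and Section 9 concludes.

\section{Uniform a priori estimates}

We fix the exponents
\[
p=\frac{16}5,\qquad r=\frac{192}{61}\in(3,p),\qquad q=256 .
\]
They satisfy $3/p=15/16$, $3/r=61/64$ and $\|g\|_r\le\|g\|_2^{1/36}\|g\|_p^{35/36}$. Since $q/36\ge2$,
\begin{equation}\label{interp}
\|g\|_r^q\le C\|g\|_2^2\,\|g\|_p^{q-2}.
\end{equation}
We consider a strong solution on $[0,T_1]$ with admissible data such that, for some $N$ and $R$,
\begin{equation}\label{H}
\ep\|f(t)\|_w\le\delta_0,\qquad\|f(t)\|_p\le N\quad(0\le t\le T_1),\qquad\int_0^{T_1}\|f\|_r^q\,dt\le R^q .
\end{equation}
We use three kinds of constants, none of which depends on $\ep$ or $T_1$:
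\begin{itemize}
\item $c$, $C$ and the constant implied by $\lesssim$ depend only on $\Omega$;
\item $C_*$ depends on $\Omega$, $M_0$ and $R$, but \emph{not} on $N$;
\item $\Lambda$ depends on $\Omega$, $M_0$, $R$ and $N$.
\end{itemize}
Statements involving $\pt f$ or $\cD(f)$ are meant for almost every $t$.

\begin{thm}\label{apriori}
There are $\delta_0,\ep_1>0$, depending only on $\Omega$, such that \eqref{H} implies, for $\ep\le\ep_1$ and $t\le T_1$,
\begin{gather}
\|f(t)\|_w\le\Lambda\ep^{-15/16},\label{A1}\\
\|f(t)\|^2+\int_t^{T_1}\big(\|f\|_2^2+\cD(f)^2\big)\le C_*e^{-ct},\qquad\|\ep\pt f(t)\|\le C_*,\label{A2}\\
\cD(f(t))\le\Lambda\ep^{-2/5},\qquad\|f(t)\|_p\le C_*+\Lambda\ep^{3/128}.\label{A3}
\end{gather}
\end{thm}

These estimates are proved in Propositions \ref{Linf}, \ref{energy}, \ref{improved} and \ref{Lp}.

\section{Preliminaries I: The collision operator and the moment equations}

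\subsection{The collision operator}
The following facts are classical; see \cite{CIP,GPS,Guo10}. One has $L=\nu-K$, with $K$ bounded on $L^2(\R^3)$. The operator $L$ is self-adjoint and commutes with the action of $O(3)$, and
\begin{gather}
\la Lg,g\ra_v\ge c|g^\perp|_\nu^2,\qquad|\la Lg,g'\ra_v|\lesssim|g^\perp|_\nu|g'|_\nu,\label{L}\\
|Kg(v)|\lesssim|g|_2,\qquad w|Kg(v)|\lesssim\la v\ra^{-1}\sup|wg|,\label{K}\\
\bP\Gamma(f,g)=0,\qquad|\nu^{-1/2}\Gamma(f,g)|_2\lesssim|f|_\nu|g|_\nu,\qquad\|\nu^{-1}\Gamma(f,g)\|_w\lesssim\|f\|_w\|g\|_w.\label{Gam}
\end{gather}
The functions
\[
A=\Big(v\otimes v-\frac{|v|^2}3I\Big)\sm,\qquad B=\frac{|v|^2-5}2\,v\sm
\]
are orthogonal to $\ker L$. Let $\hat A,\hat B\in(\ker L)^\perp$ solve $L\hat A=A$ and $L\hat B=B$. Then $\nu\hat A,\nu\hat B\in L^2$, $\hat A$ is even and $\hat B$ is odd. By \cite{BGL}, there are $\eta,\kappa>0$ such that
\begin{equation}\label{coef}
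\la A_{kl},\hat A_{ij}\ra_v=\eta\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad\la B_i,\hat B_j\ra_v=\tfrac52\kappa\,\delta_{ij}.
\end{equation}
Also, if $f\in\ker L$ has moments $(\rho,u,\theta)$, then
\begin{equation}\label{quad}
\la\Gamma(f,f),\hat A\ra_v=u\otimes u-\tfrac13|u|^2I,\qquad\la\Gamma(f,f),\hat B\ra_v=\tfrac52u\theta .
\end{equation}

\subsection{Green's formula and conservation laws}
Let $g$ solve the linear problem
\begin{equation}\label{lin}
\ep\pt g+v\cdot\na g+\ep^{-1}Lg=h,\qquad g=P_\gamma g\ \text{ on }\gamma_-,\qquad\bP h=0,
\end{equation}
with $\|g\|_w$ and $\|\nu^{-1}h\|_w$ bounded. Then $g$, $(\ep\pt+v\cdot\na)g$ and the traces of $g$ are square integrable. Hence $g\in C_tL^2_{x,v}$ and Green's formula applies \cite{CIP,Guo10}. Since $|g|_\nu^2\lesssim|g|_2\sup|wg|$, the function $g$ is also continuous in time for each norm $\|\cdot\|_a$, $a<\infty$.

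As $P_\gamma$ is an orthogonal projection in $L^2(\gamma_+,d\gamma)$, \eqref{L} gives
\begin{equation}\label{en}
\frac12\frac d{dt}\|g\|^2+c\,\cD(g)^2\le\ep^{-1}\la h,g^\perp\ra\le\|\nu^{-1/2}h\|\,\cD(g).
\end{equation}

Let $\Psi$ be a finite sum of products of a function in $H^1_{t,x}$ with a function of $v$ in $\nu^{-1}L^2$. Assume that
\begin{equation}\label{flux}
\int_{\R^3}\Psi\sm\,v\cdot n\,dv=0\quad\text{on }\p\Omega .
\end{equation}
On the boundary, $g=z[g]\sm+\mathbf 1_{\gamma_+}(1-P_\gamma)g$. Therefore
\begin{equation}\label{green}
\ep\frac d{dt}\la g,\Psi\ra-\la g,(\ep\pt+v\cdot\na)\Psi\ra+\int_{\gamma_+}(1-P_\gamma)g\,\Psi\,d\gamma=\la h-\ep^{-1}Lg,\Psi\ra .
\end{equation}
Taking $\Psi$ with values in $\ker L$, we find that the moments of $g$ satisfy
\begin{gather}
\ep\frac d{dt}(\rho,\phi)=(u,\na\phi)\qquad\text{for all }\phi\in H^1(\Omega),\label{mass}\\
\ep\pt u+\na\sigma+\dv\la g^\perp,A\ra_v=0,\qquad\tfrac32\ep\pt\theta+\dv u+\dv\la g^\perp,B\ra_v=0\qquad\text{in }H^{-1}(\Omega).\label{mom}
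\end{gather}
In particular the condition $\overline\rho=0$ is propagated.

\section{Preliminaries II: Projection operators and parabolic estimates}

The projectors $\PP$ and $\QQ$ are bounded on $H^1$ and on $L^a$ for $1<a<\infty$. The solution of the Stokes problem $-\Delta U+\na P=G$, $\dv U=0$, $U|_{\p\Omega}=0$, $\overline P=0$ satisfies
\begin{equation}\label{stokes}
\|P\|\lesssim\|G\|_{H^{-1}},\qquad\|U\|_{H^2}+\|P\|_{H^1}\lesssim\|G\| .
\end{equation}
For these facts see \cite{Galdi}. We shall also use the trace inequalities
\begin{equation}\label{trace}
\|k\|_{L^a(\p\Omega)}\lesssim\|k\|_{L^a}^{1-1/a}\|k\|_{W^{1,a}}^{1/a},\qquad\|k\|_{L^4(\p\Omega)}\lesssim\|k\|_{H^1}.
\end{equation}

On $\bH=\PP L^2(\Omega)^3\times L^2(\Omega)$ we define
\[
\bA(\phi,\psi)=(-\eta\PP\Delta\phi,-\kappa\Delta\psi),\qquad D(\bA)=\bH\cap H^2\cap H^1_0 .
\]
This operator is self-adjoint and positive, with compact inverse. Moreover $\|\Phi\|_{H^j}\sim\|\bA^{j/2}\Phi\|$ on $D(\bA)$ for $j=1,2$. The $L^a$ theory of the Stokes and heat semigroups \cite{Sol,Giga81,Giga86} gives, for $k\in\bH\cap L^a$, $1<a\le b<\infty$ and $j=0,1,2$,
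\begin{equation}\label{semi}
\|e^{-\lambda\bA}k\|_{W^{j,b}}\le C_{a,b}\,\lambda^{-\frac j2-\frac32(\frac1a-\frac1b)}e^{-c\lambda}\|k\|_{L^a},\qquad\lambda>0 .
\end{equation}
Finally, let $I_\tau k=\int_0^\tau e^{-\lambda\bA}k\,d\lambda$. By the spectral theorem,
\begin{equation}\label{Itau}
\bA I_\tau k=(1-e^{-\tau\bA})k,\qquad\|I_\tau k\|_{H^j}\lesssim\tau^{1-j/2}\|k\|\quad(j=0,1,2).
\end{equation}

\section{Control of the $L^\infty$ norm}

The argument of this section is a version of the $L^p$--$L^\infty$ method of \cite{Guo10,EGKM18}. As in \cite{GJZ}, a single reflection suffices when $\ep$ is small.

Let $\lambda_b=\inf\{\lambda>0:x-\ep\lambda v\notin\Omega\}$ and $\lambda_1=\min(\lambda_b,t/\ep^2)$. The solution of
\[
(\ep^2\pt+\ep v\cdot\na+\nu)g=S,\qquad g|_{t=0}=g_0,\qquad g=z\sm\ \text{ on }\gamma_-
\]
is given by
\begin{equation}\label{char}
g=e^{-\nu\lambda_1}g_{\rm in}+\cT S,\qquad\cT S(t,x,v)=\int_0^{\lambda_1}e^{-\nu\lambda}S(t-\ep^2\lambda,x-\ep\lambda v,v)\,d\lambda .
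\end{equation}
Here $g_{\rm in}$ is the value of $g_0$ or of $z\sm$ at the foot of the characteristic. Thus
\begin{equation}\label{pt}
|g|\le w^{-1}\|g_0\|_w+\sm\,e^{-\nu\lambda_b}\|z\|_{L^\infty}+\cT|S| .
\end{equation}
Problem \eqref{eqf} corresponds to $g=f$, $S=Kf+\ep\Gamma(f,f)$ and $z=z[f]$.

The domain satisfies an interior ball condition with some radius $r_0$. Hence $\lambda_b\ge2r_0(v\cdot n)/(\ep|v|^2)$ on $\gamma_+$. By dominated convergence, there is $\ep_1$ such that
\[
\sqrt{2\pi}\sup_{x\in\p\Omega}\int_{v\cdot n>0}\mu\,e^{-\nu\lambda_b}\,v\cdot n\,dv\le\frac12\qquad\text{for }\ep\le\ep_1 .
\]
The affine map $z\mapsto z[g]$ is then a contraction of $L^\infty$. So there is exactly one solution with diffuse reflection. By \eqref{pt}, it satisfies
\begin{equation}\label{zest}
\|z\|_{L^\infty}\lesssim\|g_0\|_w+\sup_{t,x}\int w^{-1}\cT|S|\,dv,\qquad\sup_t\|g\|_w\lesssim\|g_0\|_w+\sup_{t,x,v}w\,\cT|S| .
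\end{equation}

\begin{lem}\label{local}
There are $\delta_1,c_1,C_1>0$ with the following property. If $\ep\le\ep_1$ and $\ep\|f_0\|_w\le\delta_1$, then \eqref{eqf} with datum $f_0$ has a strong solution on $[0,c_1\ep^2]$, and $\|f\|_w\le C_1\|f_0\|_w$. On any time interval, there is at most one solution with $\ep\|f\|_w\le\delta_1$.
\end{lem}

\begin{proof}
For $t\le c_1\ep^2$, \eqref{K} and \eqref{Gam} give
\[
w\,\cT|Kg|\lesssim c_1\sup_t\|g\|_w,\qquad w\,\cT|\ep\Gamma(g,g')|\lesssim\ep\sup_t\|g\|_w\,\sup_t\|g'\|_w .
\]
For small $c_1$ and $\delta_1$, existence follows from \eqref{zest} and the contraction principle. The same bounds, applied to the difference of two solutions on successive intervals, give uniqueness.
\end{proof}

From now on $\delta_0\le\delta_1$.

\begin{prop}\label{Linf}
If $\delta_0$ is small enough, \eqref{H} implies $\|f(t)\|_w\lesssim M_0+\ep^{-3/p}N$. In particular \eqref{A1} holds.
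\end{prop}

\begin{proof}
Let $M=\sup_t\|f\|_w$ and $M_1=M_0+\ep M^2+\ep^{-3/p}N$. Let $a(t,x)=|f(t,x)|_2$, extended by zero outside $[0,T_1]\times\Omega$. We use \eqref{K}, H\"older's inequality in $v$, and the change of variables $v\mapsto x-\ep\lambda v$. Since $3/p<1$, this gives
\begin{align*}
\int w^{-1}\cT|Kf|\,dv&\lesssim\int_0^\infty e^{-c\lambda}\int w^{-1}a(t-\ep^2\lambda,x-\ep\lambda v)\,dv\,d\lambda\\
&\lesssim N\int_0^\infty e^{-c\lambda}(\ep\lambda)^{-3/p}\,d\lambda\lesssim M_1 .
\end{align*}
Also $w\,\cT|\ep\Gamma(f,f)|\lesssim\ep M^2$. By \eqref{zest} we get $\|z[f]\|_{L^\infty}\lesssim M_1$, and then \eqref{pt} gives $\int w^{-1}|f|\,dv\lesssim M_1$. Therefore
\[
a^2\le M\int w^{-1}|f|\,dv\lesssim MM_1 .
\]
We now return to \eqref{pt}. We use the second bound in \eqref{K} for $|v|\ge V$ and the first one for $|v|\le V$, and obtain
\[
M\lesssim M_1+\sup w\nu^{-1}|Kf|\lesssim M_1+V^{-2}M+\la V\ra^4(MM_1)^{1/2}.
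\]
For $V$ large this yields $M\lesssim M_1$. Finally, the term $\ep M^2\le\delta_0M$ is absorbed.
\end{proof}

\section{Energy estimates}

\subsection{Estimate of the macroscopic part}
Let $g$ solve \eqref{lin}, with moments $(\rho,u,\theta)$ and $\overline\rho=0$. We adapt the test functions of \cite{EGKM13} by regularizing the moments at the scale of the mean free path. With $\cL=\Delta+\frac13\na\dv$, set
\[
\tilde\rho=(1-\ep^2\Delta)^{-1}\rho,\qquad\tilde u=(1-\ep^2\cL)^{-1}u,\qquad\tilde\theta=(1-\ep^2\Delta)^{-1}\theta .
\]
The boundary condition is Neumann for $\tilde\rho$, and Dirichlet for $\tilde u$ and $\tilde\theta$. Define
\[
X_\rho^2=-(\rho,\Delta\tilde\rho),\quad X_u^2=-(u,\cL\tilde u),\quad X_\theta^2=-(\theta,\Delta\tilde\theta),\quad X^2=X_\rho^2+X_u^2+X_\theta^2 .
\]
For instance, $X_\theta^2=\|\na\tilde\theta\|^2+\ep^2\|\Delta\tilde\theta\|^2$ and $\theta-\tilde\theta=-\ep^2\Delta\tilde\theta$. Elliptic regularity, Poincar\'e's inequality and \eqref{trace} give, for each $m\in\{\rho,u,\theta\}$,
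\begin{equation}\label{Xm}
\|\tilde m\|_{H^1}+\ep\|\tilde m\|_{H^2}+\ep^{1/2}\|\na\tilde m\|_{L^2(\p\Omega)}+\ep^{-1}\|m-\tilde m\|\lesssim X_m\lesssim\ep^{-1}\|m\| .
\end{equation}
Put $\cG^2=X^2+\cD(g)^2$, and let $\tilde g$ be the element of $\ker L$ with moments $(\tilde\rho,\tilde u,\tilde\theta)$. Then
\begin{equation}\label{gtilde}
\|\tilde g\|_2\lesssim\|g\|,\qquad\|\tilde g\|_6\lesssim\cG,\qquad\|g-\tilde g\|_2\lesssim\ep\cG,\qquad\|g\|_2\lesssim\cG .
\end{equation}

\begin{lem}\label{macro}
There is a quadratic functional $\cE(g)\sim\|g\|^2$ such that
\[
\frac d{dt}\cE+c\,\cG^2\le C\|\nu^{-1/2}h\|^2 .
\]
\end{lem}

\begin{proof}
Write $\cD=\cD(g)$ and $H=\|\nu^{-1/2}h\|$. Split the moments as $m=\tilde m+(m-\tilde m)$ in \eqref{mass}--\eqref{mom}. Each $\ep\pt m$ then takes the form $G_0+\dv G_1$. This holds in $(H^1)'$ for $m=\rho$, because $\tilde u\in H_0^1$, and in $H^{-1}$ otherwise. The energy estimate for the resolvents bounds $\|\ep\pt\tilde m\|+\ep\|\na\ep\pt\tilde m\|$ by $C(\|G_0\|+\ep^{-1}\|G_1\|)$. Hence
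\begin{equation}\label{dots}
\|\ep\pt\tilde\rho\|+\ep\|\na\ep\pt\tilde\rho\|\lesssim X_u,\qquad\ep\|\na\ep\pt(\tilde u,\tilde\theta)\|\lesssim X+\cD .
\end{equation}

We apply \eqref{green} to
\[
\Psi_\theta=B\cdot\na\tilde\theta,\qquad\Psi_u=A:\na\tilde u,\qquad\Psi_\rho=\sm\,v\cdot\na\tilde\rho .
\]
Condition \eqref{flux} holds in each case, because $B$ and $A$ are orthogonal to $\ker L$ and $\p_n\tilde\rho=0$. Computing Gaussian moments, we find
\begin{gather*}
-\la\bP g,v\cdot\na\Psi_\theta\ra=\tfrac52X_\theta^2,\qquad-\la\bP g,v\cdot\na\Psi_u\ra=X_u^2,\\
-\la\bP g,v\cdot\na\Psi_\rho\ra=X_\rho^2-(\theta,\Delta\tilde\rho).
\end{gather*}
Here $|(\theta,\Delta\tilde\rho)|\le|(\na\tilde\theta,\na\tilde\rho)|+|(\theta-\tilde\theta,\Delta\tilde\rho)|\lesssim X_\theta X_\rho$.

By \eqref{Xm} and \eqref{L}, for each of the three test functions,
\[
|\la g^\perp,v\cdot\na\Psi\ra|+\Big|\int_{\gamma_+}(1-P_\gamma)g\,\Psi\,d\gamma\Big|+|\la h-\ep^{-1}Lg,\Psi\ra|\lesssim(\cD+H)X .
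\]
Since $\Psi_\theta$ and $\Psi_u$ are orthogonal to $\ker L$, \eqref{dots} gives
\[
|\la g,\ep\pt(\Psi_\theta+\Psi_u)\ra|\lesssim\cD(X+\cD).
\]
It also gives
\[
|\la g,\ep\pt\Psi_\rho\ra|=|-(\dv\tilde u,\ep\pt\tilde\rho)+(u-\tilde u,\na\ep\pt\tilde\rho)|\lesssim X_u^2 .
\]

Let $J=\ep\la g,\Psi_\theta+\Psi_u+\alpha\Psi_\rho\ra$, with $\alpha>0$ a small constant. Adding the three identities and using Young's inequality, we obtain
\[
\frac{dJ}{dt}+cX^2\le C(\cD^2+H^2).
\]
Moreover $|J|\lesssim\|g\|^2$ by \eqref{Xm}. In view of \eqref{en}, the functional $\cE=\|g\|^2+\alpha'J$ has the required properties for small $\alpha'>0$.
\end{proof}

\subsection{Estimates of the solution and of its weighted time derivative}

\begin{prop}\label{energy}
If $\delta_0$ is small enough, \eqref{H} implies \eqref{A2}. In addition, $\int_0^{T_1}X^2\,dt\le C_*$, where $X$ is associated with $f$.
\end{prop}

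\begin{proof}
Suppose that $h=\Gamma(f',g)$ in \eqref{lin}, with $\ep\|f'\|_w\le2\delta_0$. We write $g=(g-\tilde g)+\tilde g$. By \eqref{Gam}, H\"older's inequality and \eqref{gtilde},
\[
\|\nu^{-1/2}h\|\lesssim\delta_0\cG+\|f'\|_r\|g\|^{1-3/r}\cG^{3/r}\lesssim\delta_0\cG+\|f'\|_r\|g\|^{2/q}\cG^{1-2/q}.
\]
The second inequality uses $\|g\|\lesssim\cG$ and $1-3/r\ge2/q$. For small $\delta_0$, Lemma \ref{macro} and Young's inequality give
\begin{equation}\label{gron}
\frac d{dt}\cE+c\,\cG^2\le C\|f'\|_r^q\,\cE .
\end{equation}
Take $g=f'=f$. Since $\cE\lesssim\cG^2$, Gronwall's lemma yields
\[
\|f(t)\|^2+\int_t^{T_1}\cG^2\le C_*e^{-ct}.
\]
This proves the first part of \eqref{A2} and the bound on $X$.

Next take $g=f(\cdot+\tau)-f$ and $f'=f(\cdot+\tau)+f$. Then \eqref{gron} gives
\begin{equation}\label{shift}
\|f(t+\tau)-f(t)\|\le C_*\|f(\tau)-f_0^\ep\| .
\end{equation}
The function $d=f-f_0^\ep$ satisfies the boundary condition, vanishes at $t=0$, and solves
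\begin{gather*}
\ep\pt d+v\cdot\na d+\ep^{-1}Ld=\Gamma(f+f_0^\ep,d)+\dot f_0,\\
\dot f_0:=\Gamma(f_0^\ep,f_0^\ep)-v\cdot\na f_0^\ep-\ep^{-1}Lf_0^\ep .
\end{gather*}
By \eqref{M0} and \eqref{Gam}, $\|\dot f_0\|\lesssim M_0+M_0^2$. As in \eqref{en},
\[
\frac12\frac d{dt}\|d\|^2+c\,\cD(d)^2\le C\delta_0\big(\ep^{-1}\|d\|+\cD(d)\big)\cD(d)+\ep^{-1}\|\dot f_0\|\,\|d\| .
\]
For small $\delta_0$ we deduce $\|d(\tau)\|\le\ep^{-1}\tau e^{C\tau/\ep^2}\|\dot f_0\|$. Inserting this in \eqref{shift} for $\tau\le\ep^2$, we see that $f$ is Lipschitz in time with values in $L^2$, with constant $C_*/\ep$.
\end{proof}

\section{Uniform control of the $L^p$ norm}

In this section we assume \eqref{H}, and we write $\dot f=\ep\pt f$ and $\cD=\cD(f)$. The moments are those of $f$. By \eqref{Gam} and \eqref{A1},
\[
\|\nu^{-1/2}\Gamma(f,f)\|^2\lesssim\|f\|_p^p\|f\|_w^{4/5}\le\Lambda\ep^{-3/4}.
\]
Multiplying \eqref{en} by $\ep$, we obtain
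\begin{equation}\label{Dpt}
\ep\cD^2\le C|\la f,\dot f\ra|+\Lambda\ep^{1/4}.
\end{equation}
In particular, by \eqref{A2},
\begin{equation}\label{crude}
\cD\le\Lambda\ep^{-1/2}.
\end{equation}

\subsection{Uniform estimates for the fast part}

\begin{lem}\label{fast}
One can write $\sigma=\sigma_1+\sigma_2$ in such a way that
\[
\|\QQ u\|_{H^1}+\|\sigma_1\|_{H^1}\le C_*,\qquad\|\sigma_2\|\lesssim\|f^\perp\|\lesssim\ep\cD .
\]
\end{lem}

\begin{proof}
By \eqref{mass}, $\QQ u$ is the gradient of the solution of a homogeneous Neumann problem with source $\ep\pt\rho$. Hence $\|\QQ u\|_{H^1}\lesssim\|\dot f\|$.

Let $(U,\sigma_1)$ solve the Stokes problem with force $-\ep\pt u$, normalized by $\overline{\sigma_1}=\overline\sigma$. By \eqref{stokes}, $\|\sigma_1\|_{H^1}\lesssim\|\dot f\|+\|f\|$. By \eqref{mom},
\[
-\Delta U+\na(\sigma_1-\sigma)=\dv\la f^\perp,A\ra_v .
\]
The first bound in \eqref{stokes} now gives $\|\sigma-\sigma_1\|\lesssim\|f^\perp\|$.
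\end{proof}

\subsection{The equation of the slow part}
Set $y=(\PP u,s)\in\bH$. For $\Phi=(\phi,\psi)\in D(\bA)$, put
\[
\Xi=\hat A:\na\phi+\tfrac25\hat B\cdot\na\psi .
\]

\begin{lem}\label{slow}
For almost every $t$ and all $\Phi\in D(\bA)$,
\begin{equation}\label{eqy}
(\pt y,\Phi)+(y,\bA\Phi)=\ell(t;\Phi),
\end{equation}
where
\begin{equation}\label{ell}
\begin{aligned}
\ell(t;\Phi)={}&\eta(\QQ u,\Delta\phi)+\tfrac25\kappa(\sigma,\Delta\psi)+\la\Gamma(f,f)-\dot f,\Xi\ra\\
&+\la f^\perp,v\cdot\na\Xi\ra-\int_{\gamma_+}(1-P_\gamma)f\,\Xi\,d\gamma .
\end{aligned}
\end{equation}
Moreover, with $p'=16/11$,
\begin{equation}\label{ellb}
\begin{aligned}
|\ell(t;\Phi)|\le{}&C_*\big(\|\Phi\|_{H^1}+\|\na\Phi\|_{L^{p'}(\p\Omega)}\big)+C\int_\Omega|f|_\nu^2\,|\na\Phi|\,dx\\
&+C\cD\big(\ep\|\Phi\|_{H^2}+\ep^{1/2}\|\na\Phi\|_{L^2(\p\Omega)}\big).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
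We use \eqref{green} with $\Psi=\Psi_0+\ep\Xi$, where
\[
\Psi_0=\big(v\cdot\phi+\tfrac15(|v|^2-5)\psi\big)\sm .
\]
The function $\Psi_0$ vanishes on $\p\Omega$, and $\Xi$ is orthogonal to $\ker L$, so \eqref{flux} holds. We have $\la f,\Psi_0\ra=(y,\Phi)$. Since $\dv\phi=0$, we also have $v\cdot\na\Psi_0=L\Xi$. Thus the terms $\la f,v\cdot\na\Psi_0\ra$ and $\la Lf,\Xi\ra$ cancel. After division by $\ep$, there remains
\[
(\pt y,\Phi)-\la\bP f,v\cdot\na\Xi\ra=\la\Gamma(f,f)-\dot f,\Xi\ra+\la f^\perp,v\cdot\na\Xi\ra-\int_{\gamma_+}(1-P_\gamma)f\,\Xi\,d\gamma .
\]
By \eqref{coef} and parity, $\la\bP f,v\cdot\na\Xi\ra=\eta(u,\Delta\phi)+\kappa(\theta,\Delta\psi)$. Since $(u,\theta)=y+(\QQ u,\frac25\sigma)$, this proves \eqref{eqy}.

For $k\in H^1$, an integration by parts and \eqref{trace} give, since $p\le4$,
\begin{equation}\label{ibp}
|(k,\Delta\Phi)|\lesssim\|k\|_{H^1}\big(\|\Phi\|_{H^1}+\|\na\Phi\|_{L^{p'}(\p\Omega)}\big).
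\end{equation}
We apply this to $\QQ u$ and $\sigma_1$. The contribution of $\sigma_2$ is at most $C\ep\cD\|\Phi\|_{H^2}$. The other terms are bounded by \eqref{Gam}, \eqref{A2} and the definition of $\cD$.
\end{proof}

For $k\in\bH$, let $\Phi_\lambda=e^{-\lambda\bA}k$ and $\Phi^\circ=I_{\ep^2}k$. By \eqref{Itau}, $k=\Phi_{\ep^2}+\bA\Phi^\circ$. For the first term we integrate \eqref{eqy} along the semigroup. For the second we use \eqref{eqy} at time $t$ only. This gives the formula
\begin{equation}\label{duh}
(y(t),k)=(y(0),\Phi_{t+\ep^2})+\int_{\ep^2}^{t+\ep^2}\ell(t+\ep^2-\lambda;\Phi_\lambda)\,d\lambda+\ell(t;\Phi^\circ)-(\pt y(t),\Phi^\circ).
\end{equation}
By \eqref{A2} and \eqref{Itau}, the last term satisfies
\begin{equation}\label{last}
|(\pt y,\Phi^\circ)|\le C_*\ep\|k\| .
\end{equation}

\subsection{Improved estimate of the dissipation}

\begin{lem}\label{half}
For $\ep^2\le\tau\le1$ and $t\le T_1$, we have $\|(1-e^{-\tau\bA})y(t)\|\le\Lambda\tau^{1/4}$.
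\end{lem}

\begin{proof}
The norms $\|\na\Phi\|_{L^3}$ and $\|\na\Phi\|_{L^2(\p\Omega)}$ are both at most $C\|\Phi\|_{H^1}^{1/2}\|\Phi\|_{H^2}^{1/2}$. Also $\|f\|_3\le\Lambda$. So \eqref{ellb} and \eqref{crude} give
\begin{equation}\label{ell2}
|\ell(t;\Phi)|\le\Lambda\|\Phi\|_{H^1}^{1/2}\|\Phi\|_{H^2}^{1/2}+\Lambda\ep^{1/2}\|\Phi\|_{H^2}.
\end{equation}

We apply \eqref{duh} to $k=(1-e^{-\tau\bA})k'$, with $\|k'\|=1$. By the spectral theorem, $\|\Phi_\lambda\|_{H^j}\lesssim\lambda^{-j/2}\min(1,\tau/\lambda)$. The integral in \eqref{duh} is therefore at most
\[
\Lambda\int_{\ep^2}^\infty\big(\lambda^{-3/4}+\ep^{1/2}\lambda^{-1}\big)\min(1,\tau/\lambda)\,d\lambda\le\Lambda\tau^{1/4},
\]
because $\ep^{1/2}\le\lambda^{1/4}$ on the domain of integration. By \eqref{Itau}, \eqref{ell2} and \eqref{last}, the last two terms of \eqref{duh} are at most $\Lambda\ep^{1/2}\le\Lambda\tau^{1/4}$.

The first term is at most $\|(1-e^{-\tau\bA})y(0)\|$, and $\|y(0)\|_{H^1}\lesssim M_0$. For any unit vector $k''\in\bH$, \eqref{ibp} and \eqref{Itau} give
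\[
|((1-e^{-\tau\bA})y(0),k'')|=|(y(0),\bA I_\tau k'')|\lesssim M_0\|I_\tau k''\|_{H^1}^{1/2}\|I_\tau k''\|_{H^2}^{1/2}\lesssim M_0\tau^{1/4}.
\]
This proves the estimate for almost every $t$, and by continuity for all $t$.
\end{proof}

\begin{prop}\label{improved}
We have $\cD\le\Lambda\ep^{-2/5}$.
\end{prop}

\begin{proof}
Let $\tau=\ep^{4/5}$ and $\chi=\min\big(1,\tau^{-1/2}\operatorname{dist}(x,\p\Omega)\big)$. For $k\in H^1$, the trace inequality on the surfaces parallel to $\p\Omega$ gives $\|(1-\chi)k\|\lesssim\tau^{1/4}\|k\|_{H^1}$. At a fixed time, define
\[
(u^\sharp,\theta^\sharp)=e^{-\tau\bA}y+\chi\,\big(\QQ u,\tfrac25\sigma_1\big)\in H_0^1,\qquad\rho^\sharp=\sigma_1-\theta^\sharp\in H^1 .
\]
Let $f^\sharp\in\ker L$ have these moments. By Lemmas \ref{fast} and \ref{half} and by \eqref{crude},
\begin{equation}\label{sharp}
\|f-f^\sharp\|\le\Lambda\tau^{1/4},\qquad\|\na(u^\sharp,\theta^\sharp)\|\le\Lambda\tau^{-1/2}.
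\end{equation}

The functions $\rho^\sharp$, $u^\sharp$, $\theta^\sharp$ are allowed as test functions in \eqref{mass}--\eqref{mom}. Hence
\begin{align*}
\la\dot f,f^\sharp\ra&=(\ep\pt\rho,\rho^\sharp)+(\ep\pt u,u^\sharp)+\tfrac32(\ep\pt\theta,\theta^\sharp)\\
&=(u,\na\sigma_1)+(\sigma,\dv u^\sharp)+(\la f^\perp,A\ra_v,\na u^\sharp)+(\la f^\perp,B\ra_v,\na\theta^\sharp).
\end{align*}
The acoustic terms nearly cancel. Indeed, $(\sigma_1,\dv u^\sharp)=-(u^\sharp,\na\sigma_1)$, so that
\[
(u,\na\sigma_1)+(\sigma,\dv u^\sharp)=(u-u^\sharp,\na\sigma_1)+(\sigma_2,\dv u^\sharp).
\]
Using \eqref{sharp}, \eqref{A2} and Lemma \ref{fast}, we obtain
\[
|\la f,\dot f\ra|\le\|f-f^\sharp\|\,\|\dot f\|+|\la\dot f,f^\sharp\ra|\le\Lambda\tau^{1/4}+\Lambda\tau^{-1/2}\ep\cD .
\]
By \eqref{Dpt} and Young's inequality,
\[
\ep\cD^2\le\Lambda\big(\tau^{1/4}+\ep/\tau+\ep^{1/4}\big)\le\Lambda\ep^{1/5}.\qedhere
\]
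\end{proof}

\subsection{The $L^p$ estimate}

\begin{prop}\label{Lp}
We have $\|f(t)\|_p\le C_*+\Lambda\ep^{3/128}$.
\end{prop}

\begin{proof}
Let $k\in\bH$, and let $b=96/35$, so that $1/b+2/r=1$. By \eqref{semi} with $a=p'$ and by \eqref{trace}, we have the following bounds, each up to a factor $Ce^{-c\lambda}\|k\|_{L^{p'}}$:
\begin{gather*}
\|\Phi_\lambda\|_{H^1}\le\lambda^{-25/32},\qquad\|\na\Phi_\lambda\|_{L^{p'}(\p\Omega)}\le\lambda^{-27/32},\qquad\|\na\Phi_\lambda\|_{L^b}\le\lambda^{-63/64},\\
\|\na\Phi_\lambda\|_{L^2(\p\Omega)}\le\lambda^{-33/32},\qquad\|\Phi_\lambda\|_{H^2}\le\lambda^{-41/32}.
\end{gather*}
We estimate the terms of \eqref{duh} by means of \eqref{ellb}.

\emph{The initial term} is at most $CM_0\|k\|_{L^{p'}}$.

\emph{The integral.} The first term of \eqref{ellb} contributes at most $C_*\|k\|_{L^{p'}}$, since $25/32$ and $27/32$ are less than one. The second term is at most $C\|f\|_r^2\|\na\Phi_\lambda\|_{L^b}$. Now $\|f\|_r^2$ has norm at most $R^2$ in $L^{128}(0,T_1)$, and $\lambda^{-63/64}e^{-c\lambda}\in L^{128/127}(\R_+)$. So this term contributes at most $CR^2\|k\|_{L^{p'}}$. By Proposition \ref{improved}, the third term contributes at most
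\[
\Lambda\ep^{-2/5}\big(\ep\cdot\ep^{-9/16}+\ep^{1/2}\cdot\ep^{-1/16}\big)\|k\|_{L^{p'}}\le\Lambda\ep^{3/80}\|k\|_{L^{p'}}.
\]

\emph{The term $\ell(t;\Phi^\circ)$.} For the first two terms of \eqref{ellb}, we integrate the bounds on $\Phi_\lambda$ over $(0,\ep^2)$ and use $\|f(t)\|_r\le\Lambda$. This gives $\Lambda\ep^{1/32}\|k\|_{L^{p'}}$. By \eqref{Itau} and \eqref{trace}, the third term is at most $C\ep\cD\|k\|\le\Lambda\ep^{3/5}\|k\|$.

Together with \eqref{last}, these bounds control $(y,k)$. The vector $m=(\rho,u,\theta)$ is a fixed linear function of $y$, $\QQ u$, $\sigma_1$ and $\sigma_2$. We use Lemma \ref{fast}, the embedding $H^1\subset L^p$, and the boundedness of $\PP$ on $L^{p'}$. For every $k\in L^2(\Omega)^5$ we obtain
\[
|(m,k)|\le\big(C_*+\Lambda\ep^{1/32}\big)\|k\|_{L^{p'}}+\Lambda\ep^{3/5}\|k\| .
\]
Choose $k=|m|^{p-2}m$. Then $\|k\|_{L^{p'}}=\|m\|_{L^p}^{p-1}$ and $\|k\|\le\|m\|_{L^p}^{p/2}\|m\|_{L^\infty}^{p/2-1}$. Therefore
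\[
\|m\|_{L^p}\le C_*+\Lambda\ep^{1/32}+\Lambda\,(\ep^{3/5})^{2/p}\|f\|_w^{1-2/p}.
\]
By interpolation, $\|f^\perp\|_p\lesssim(\ep\cD)^{2/p}\|f\|_w^{1-2/p}$, which is bounded by the last term above. By \eqref{A1}, this last term is at most $\Lambda\ep^{3/8-45/128}=\Lambda\ep^{3/128}$. The estimate follows for almost every $t$, and for all $t$ by continuity.
\end{proof}

The proof of Theorem \ref{apriori} is complete.

\section{Convergence}

\subsection{Uniqueness for the limit system}

\begin{lem}\label{limit}
Under \eqref{serrin}, problem \eqref{NSF}, \eqref{IC} has a weak solution $(u^0,\theta^0)$ on $[0,T)$ with
\[
\theta^0\in L^\infty((0,T)\times\Omega)\cap L^2(0,T;H_0^1).
\]
For $T'<T$, it is the only weak solution in $L^\infty(0,T';L^p)\cap L^2(0,T';H^1_0)$.
\end{lem}

\begin{proof}
Uniqueness of $u^0$ in this class is Serrin's theorem, since $p>3$. The form $\beta(\theta,\psi)=(\theta-\frac25\overline\theta,\psi)$ is a scalar product on $L^2$, equivalent to the usual one. The temperature equation reads
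\[
\frac d{dt}\beta(\theta^0,\psi)+\kappa(\na\theta^0,\na\psi)=(u^0\theta^0,\na\psi),\qquad\psi\in H_0^1 .
\]
The right-hand side is a bounded form on $H_0^1\times H^1_0$ which vanishes on the diagonal. By the variational theory of parabolic equations, there is a unique solution, and it lies in $L^\infty(0,T;L^2)\cap L^2(0,T;H_0^1)$.

The function $s^0=\theta^0-\frac25\overline{\theta^0}$ solves $\pt s^0+u^0\cdot\na s^0=\kappa\Delta s^0$. Its initial value is bounded by \eqref{M0}, and so is its boundary value $-\frac25\overline{\theta^0}$ by the energy bound. By the maximum principle, $s^0$ and $\theta^0$ are bounded.
\end{proof}

\subsection{Passage to the limit}

\begin{prop}\label{conv}
Assume the hypotheses of Theorem \ref{thm1}, fix $N$ and $R$, and let $\ep\to0$ along a sequence. Let $f^\ep$ be strong solutions on $[0,T_\ep)$, with $T_\ep\le T$, which satisfy \eqref{H} for every $T_1<T_\ep$. Then
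\[
\int_0^{T_\ep}\|f^\ep-f^0\|_2^2\,dt\longrightarrow0 .
\]
Moreover $y^\ep\to(u^0,s^0)$ in $C([0,T'];\bH)$ for every $T'<\liminf T_\ep$.
\end{prop}

\begin{proof}
It suffices to prove this along a subsequence, so we may assume that $T_\ep\to T_*\in[0,\infty]$. If $T_*<\infty$, the integrand is bounded. If $T_*=\infty$, the contribution of large times is uniformly small, by \eqref{A2} and Lemma \ref{limit}. In both cases it is enough to prove convergence on $[0,T']$ for each $T'<T_*$.

\emph{Step 1: Damping of the fast part.} We claim that
\[
e_\ep:=\|\QQ u^\ep\|+\|\sigma^\ep-\overline{\sigma^\ep}\|\longrightarrow0\quad\text{in }L^2(0,T').
\]
The mechanism is that of \cite{DGLM,JM}. We argue by compactness, in the spirit of \cite{CKRZ}, rather than by constructing boundary layers.

Suppose that the claim fails. Since $e_\ep$ is bounded, there are $\alpha>0$ and a subsequence for which $e_\ep\ge\alpha$ on a subset of $(\alpha,T'-\alpha)$ of measure at least $\alpha$. By Proposition \ref{energy}, $X^2\mathbf 1_{(0,T')}$ is bounded in $L^1$. The weak type $(1,1)$ maximal inequality provides $C_2$ and times $t_\ep$ in this subset such that Lemma \ref{fast} holds at $t_\ep$ and
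\begin{equation}\label{maxf}
\int_{|t-t_\ep|<\ep S}X^2\,\mathbf 1_{(0,T')}\,dt\le C_2\,\ep S\qquad\text{for all }S>0 .
\end{equation}

By \eqref{A2}, the functions $\lambda\mapsto(\rho^\ep,u^\ep,\theta^\ep)(t_\ep+\ep\lambda)$ are bounded and uniformly Lipschitz with values in $L^2$. Along a subsequence they converge weakly in $L^2$, for each $\lambda\in\R$, to a Lipschitz limit $(\rho,u,\theta)(\lambda)$. By Lemma \ref{fast} and \eqref{A3}, $\QQ u^\ep(t_\ep)$ and $\sigma^\ep(t_\ep)$ converge strongly. Hence
\begin{equation}\label{nontriv}
\|\QQ u(0)\|+\|\sigma(0)-\overline\sigma(0)\|\ge\alpha .
\end{equation}
By \eqref{maxf} and \eqref{Xm}, $\theta\in L^2_{\rm loc}(\R;H_0^1)$. Since $\|(f^\ep)^\perp\|\to0$ uniformly in time, the limits of \eqref{mass}--\eqref{mom} are
\[
\frac d{d\lambda}(\rho,\phi)=(u,\na\phi)\quad(\phi\in H^1),\qquad\p_\lambda u+\na\sigma=0,\qquad\p_\lambda\theta=\tfrac23\p_\lambda\rho .
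\]

Mollify these functions in $\lambda$, and set $\zeta=\p_\lambda\rho=\frac32\p_\lambda\theta$. Then $\zeta$ is smooth in $\lambda$ with values in $H_0^1$, and $\p_\lambda\sigma=\frac53\zeta$. Consequently
\[
\frac{d^2}{d\lambda^2}(\zeta,\phi)=-\tfrac53(\na\zeta,\na\phi)\qquad\text{for all }\phi\in H^1(\Omega).
\]
The extension of $\zeta$ by zero therefore solves the wave equation in $\R\times\R^3$, and it is supported in $\R\times\overline\Omega$. By Huygens' principle it vanishes identically. It follows that $\QQ u=0$, and then $\na\sigma=-\QQ\p_\lambda u=0$. Removing the mollification, we contradict \eqref{nontriv}. The claim is proved.

\emph{Step 2: Compactness of the slow part.} By \eqref{eqy} and \eqref{ell2}, $|(\pt y^\ep,\Phi)|\le\Lambda\|\Phi\|_{H^2}$. For fixed $\tau>0$, the Arzel\`a--Ascoli theorem shows that $e^{-\tau\bA}y^\ep$ is precompact in $C([0,T'];\bH)$. By Lemma \ref{half}, the same is true of $y^\ep$. Since $\overline{\rho^\ep}=0$, we have $\overline{\sigma^\ep}=\overline{\theta^\ep}=\frac53\overline{s^\ep}$.

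Combining this with Step 1 and \eqref{A3}, we see that a subsequence of $f^\ep$ converges in $L^2(0,T';\|\cdot\|_2)$. Its limit takes values in $\ker L$, and its moments satisfy
\[
\QQ u=0,\qquad\rho+\theta=\overline\theta,\qquad s=\theta-\tfrac25\overline\theta .
\]
By \eqref{H}, \eqref{Xm} and Proposition \ref{energy}, $(u,\theta)\in L^\infty(0,T';L^p)\cap L^2(0,T';H_0^1)$.

\emph{Step 3: Identification of the limit.} We pass to the limit in \eqref{eqy}--\eqref{ell} for fixed $\Phi$. The term $\la\dot f^\ep,\Xi\ra=\ep\frac d{dt}\la f^\ep,\Xi\ra$ tends to zero in the sense of distributions. The last two terms of \eqref{ell} are at most $C\ep^{1/2}\cD\|\Phi\|_{H^2}$, and this tends to zero. The quadratic term converges, by \eqref{Gam}, the strong convergence and the bound on $\|f^\ep\|_p$. Using \eqref{quad}, we arrive at
\[
\frac d{dt}\big[(u,\phi)+(s,\psi)\big]-\eta(u,\Delta\phi)-\kappa(\theta,\Delta\psi)=(u\otimes u,\na\phi)+(u\theta,\na\psi).
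\]
By density, this is the weak form of \eqref{NSF}. The initial conditions \eqref{IC} hold because $y^\ep$ converges uniformly in time. By Lemma \ref{limit}, the limit is $f^0$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

By \eqref{serrin}, Lemma \ref{limit} and \eqref{interp}, the number
\[
R=1+\Big(\int_0^T\|f^0\|_r^q\,dt\Big)^{1/q}
\]
is finite. Let $C_*$ be the corresponding constant in \eqref{A3}, enlarged so that $\|f_0^\ep\|_p\le C_*$. Since $C_*$ does not depend on $N$, we may choose $N=C_*+2$. This fixes $\Lambda$. We take $\ep\le\ep_1$ so small that
\[
\Lambda\ep^{3/128}\le1,\qquad(1+C_1)\big(\ep M_0+\Lambda\ep^{1/16}\big)\le\delta_0 .
\]

Let $T_\ep$ be the supremum of the times $T_1<T$ such that a strong solution satisfying \eqref{H} exists on $[0,T_1]$. By Lemma \ref{local}, $T_\ep>0$, and these solutions are restrictions of a single solution $f^\ep$ on $[0,T_\ep)$. By Theorem \ref{apriori},
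\[
\ep\|f^\ep\|_w\le\Lambda\ep^{1/16},\qquad\|f^\ep\|_p\le N-1\qquad\text{on }[0,T_\ep).
\]

Suppose that $T_\ep<T$. Applying Lemma \ref{local} from a time close to $T_\ep$, we extend the solution beyond $T_\ep$ with $\ep\|f^\ep\|_w\le\delta_0$. By continuity, $\|f^\ep\|_p\le N$ also persists for a while. The definition of $T_\ep$ then forces
\begin{equation}\label{sat}
\int_0^{T_\ep}\|f^\ep\|_r^q\,dt=R^q .
\end{equation}
If this happened along a sequence $\ep\to0$, Proposition \ref{conv} and \eqref{interp} would give
\[
\int_0^{T_\ep}\|f^\ep-f^0\|_r^q\,dt\longrightarrow0 .
\]
The upper limit of the left-hand side of \eqref{sat} would then be at most $(R-1)^q$, a contradiction.

Hence $T_\ep=T$ for all small $\ep$. The bounds of Theorem \ref{thm1} follow from Theorem \ref{apriori}, and uniqueness follows from Lemma \ref{local}. Theorem \ref{thm2} is Proposition \ref{conv} with $T_\ep=T$. \qed

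\end{document}
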